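# Exact Critical Transport in a Disordered 1-D Floquet Symmetry Protected Topological Phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the disordered, periodically driven Su-Schrieffer-Heeger chain, each topological transition makes the localization length diverge at quasienergy $0$ or $\pi/T$. Here we determine how a particle moves at and near these transitions. For arbitrary bond distributions with bounded densities, we prove a scaling law for the time- and disorder-averaged position distribution on the infinite chain. Its error is uniform in time and in the distance to the transition. At a generic transition, the probability of having moved at least $n$ cells saturates at $1/(12n)$ for large $n$, whatever the disorder. The $q$th moment of the position, $q>1$, grows as $(\log t)^{2q-2}$ with an explicit prefactor. Near a transition, the spreading is controlled by a length whose critical exponent is twice that of the edge states. We prove the same results for the static chain, where the best previous theorem was a lower bound with a smaller exponent.

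## I. Introduction and Motivation

Periodic driving produces symmetry protected topological phases with no static analogue. A simple example is the driven Su-Schrieffer-Heeger (SSH) chain, which has edge states at quasienergies $0$ and $\pi/T$ [1]. Gannot [2] found its phase diagram with bond disorder, and Rakovszky and Asbóth [3] did so for the equivalent quantum walk. Ref. [2] showed that the edge-state localization length generically diverges with exponent $1$, as in the static chain [4]. It checked numerically that all other states are localized.

These results do not say how far a particle travels, because the answer depends on states exponentially close to the critical quasienergies. Here the strong-disorder renormalization group gives a nonrigorous picture. It predicts that states form distant pairs, that lengths scale as $\log^2t$, and that averaged quantities have correlation length exponent $2$ [5,6]. The picture has been extended to Floquet chains [7]. Logarithmically slow "quantum Sinai diffusion" has also been derived by field theory [8].

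Rigorous work has concentrated on the static chain. It covers localization at nonzero energy [9] and the singularities of the density of states [10] and Lyapunov exponent [11]. The closest result to ours is due to Marković and Schulz-Baldes [12]. They show that the lowest eigenstate of a critical chain has two localization centers. For each $\alpha>1/2$, they deduce a lower bound of order $(\log t)^{(q-1)/\alpha}$ on the $q$th averaged moment, in a chain of $N$ sites at times with $\log t\asymp N^\alpha$.

Our goal is to find the exact asymptotics on the infinite chain, throughout the critical region, for both the driven and the static model. We adapt two methods: the Kunz-Souillard approach to localization [13], and the description of slow modes by valleys of a Brownian potential, which Bovier and Faggionato established for Sinai's classical walk [14].

## II. Floquet Theory

We begin by fixing notation. Let $U$ be the single-particle evolution operator over one period $T$. We write its spectrum as $e^{-i\omega}$, so that $\omega/T$ is the quasienergy, and we count time $t$ in periods.

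The lattice has sites $A$ and $B$ in each cell $i\in\mathbb Z$. Let $\chi_i$ project onto cell $i$, and $\chi_\Lambda$ onto a set of cells $\Lambda$. A particle starts on either site of cell $0$ with equal probability. Its averaged probability of being at least $n$ cells away, and its averaged moments, are

$$
P_\tau(n)=\frac1\tau\sum_{t=0}^{\tau-1}\sum_{|j|\ge n}\frac12\Big\langle\|\chi_jU^t\chi_0\|_2^2\Big\rangle,\qquad
M_q(\tau)=\sum_{n\ge1}\big[n^q-(n-1)^q\big]P_\tau(n).\tag{1}
$$

Here $\|\cdot\|_2$ is the Hilbert-Schmidt norm and $\langle\cdots\rangle$ is the expectation value. The Cesàro limit $P_\infty(n)$ always exists.

## III. Hamiltonian and its Phases

We use the drive of Ref. [2]. Intracell hoppings $2J_i$ act during the first and last quarter of the period, and intercell hoppings $2K_i$ act in between. Number the sites as $A_i=2i-1$ and $B_i=2i$. Assign the angle $\theta_k$ to bond $(k,k+1)$, with $\theta_{2i-1}=J_iT/2$ and $\theta_{2i}=K_iT/2$. Then

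$$
U=G_1G_2^2G_1,\qquad G_1=\bigoplus_{k\text{ odd}}e^{-i\theta_k\sigma_x},\qquad G_2=\bigoplus_{k\text{ even}}e^{-i\theta_k\sigma_x}.\tag{2}
$$

The chiral symmetry $S$ equals $+1$ on $A$ and $-1$ on $B$.

**Assumption.** The angles are independent, with one law for odd $k$ and one for even $k$. Modulo $\pi$, both laws have densities bounded by $\rho$.

This includes the uniform distributions of Ref. [2] for all positive widths $w_J,w_K$. Constants $C,c>0$ and error terms depend only on $\rho$, and on $q$ where it appears, unless stated otherwise.

The variable $Y_k=\log|\tan\theta_k|$ has density at most $\rho/\cosh y$. Define

$$
\gamma_0=\langle Y_1\rangle-\langle Y_2\rangle,\qquad\gamma_\pi=-\langle Y_1\rangle-\langle Y_2\rangle,\qquad\sigma^2=\operatorname{Var}Y_1+\operatorname{Var}Y_2.\tag{3}
$$

Then $c\le\sigma\le C$ and $|\gamma_e|\le C$ for $e=0,\pi$. An edge state exists at $\omega=e$ when $\gamma_e<0$, and its localization length is $1/|\gamma_e|$ [2].

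Adding $\pi/2$ to every even angle sends $U\to-U$ and $\gamma_0\to-\gamma_\pi$, and leaves $\sigma$ unchanged. Every statement about $\omega=0$ therefore has a counterpart at $\omega=\pi$.

## IV. Transfer Matrix Method

We first control the states away from the two special quasienergies. For $g\ge1$, let $\mathcal E_g=\{\omega:\operatorname{dist}(\omega,\pi\mathbb Z)>e^{-g}\}$. Define

$$
Q_g(i,j)=\sup_f\|\chi_if(U)\chi_j\|,
$$

where the supremum runs over Borel functions with $|f|\le1$ that vanish outside $\mathcal E_g$.

**Theorem 1.** *For all $g\ge1$ and all cells $i,j$,*

$$
\langle Q_g(i,j)\rangle\le Cg\,e^{-c|i-j|/g^2}.\tag{4}
$$

The proof is in Appendix A. By the RAGE theorem, $U$ almost surely has pure point spectrum at every point of the phase diagram. This establishes the localization observed numerically in Ref. [2].

The prefactor in (4) grows only logarithmically as $\omega$ approaches $0$ or $\pi$. This lets us conclude that motion over $n$ cells requires states within roughly $e^{-\sqrt n}$ of those points.

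## V. Real-space Pairing

We now turn to those states. At $\omega=0$, the formal solutions behave as $e^{V_i}$ on sublattice $A$ and $e^{-V_i}$ on sublattice $B$, where

$$
V_0=0,\qquad V_{i+1}-V_i=Y_{2i-1}-Y_{2i}.
$$

On long scales, $V$ is a Brownian motion $v$ with drift $\gamma_0$ and variance $\sigma^2$.

A local minimum $m$ and a local maximum $m'$ of $v$ form a *pair* if two conditions hold:

1. Between them, $v$ stays in $[v(m),v(m')]$.
2. Continuing outward from either endpoint, $v$ reaches the level of the other endpoint before it recrosses the level at which it started.

The pair has height $h=v(m')-v(m)$ and length $\ell=|m-m'|$. These are the singlets of Ref. [5].

For unit variance and drift $\mu$, let $\mathcal I_\mu(dh,d\ell)$ be the mean number of pairs per unit length. Appendix B derives from known results that

$$
\int_\ell e^{-s\ell}\,\mathcal I_\mu(dh,d\ell)=\frac{\mu^2\cosh\mu h}{\sinh^2\mu h}\,\frac{k}{\sinh kh}\,dh,\qquad k=\sqrt{2s+\mu^2},\tag{5}
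$$

with the limiting value at $\mu=0$. Let $\Theta$ be the positive random variable with $\langle e^{-s\Theta}\rangle=\sqrt{2s}/\sinh\sqrt{2s}$. It has an exponential tail, $\langle\Theta\rangle=1/3$ and $\langle\Theta^2\rangle=7/45$. Inverting (5) gives

$$
\Phi(x,\Gamma,\mu):=\mathcal I_\mu(h<\Gamma,\ \ell\ge x)=\int_0^\Gamma dh\,\frac{\mu^2\cosh\mu h}{h\sinh^2\mu h}\Big\langle e^{-\mu^2h^2\Theta/2}\,\mathbf 1_{h^2\Theta\ge x}\Big\rangle.\tag{6}
$$

We will show that a particle placed at one end of a pair oscillates to the other end with frequency about $e^{-h}$. If $h<\log\tau$, it spends half of its time there. We also show that no other process contributes at leading order. This gives our main result.

**Theorem 2.** *Let $\kappa=10^{-3}$. For all $n\ge1$ and $1\le\tau\le\infty$,*

$$
\Bigg|P_\tau(n)-\frac{\sigma^2}2\sum_{e=0,\pi}\Phi\Big(\sigma^2n,\ \log\tau,\ \frac{\gamma_e}{\sigma^2}\Big)\Bigg|\le\frac C{n^{1+\kappa}}.\tag{7}
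$$

The proof is in Appendix C. The main term is of order $1/n$ whenever $n\lesssim\min(\log^2\tau,\gamma_e^{-2})$ for some $e$. We have not optimized $\kappa$.

## VI. Localization Lengths and Critical Exponents

We now extract the critical behavior. Let $\ell_*=1+\max_e\min(\log^2\tau,\gamma_e^{-2})$, and suppose that it is finite. Appendix D proves the following.

**Theorem 3.** *For every $q>1$ there is $\kappa_q>0$ such that*

$$
M_q(\tau)=\frac{\sigma^{2-2q}}2\sum_{e=0,\pi}\int_{h<\log\tau}\ell^q\,d\mathcal I_{\gamma_e/\sigma^2}+O\big(\ell_*^{\,q-1-\kappa_q}\big).\tag{8}
$$

*In particular,*

$$
M_2(\tau)=\sum_{e=0,\pi}\frac{\sigma^2}{\gamma_e^2}\,\mathcal F\Big(\frac{|\gamma_e|\log\tau}{\sigma^2}\Big)+O\big(\ell_*^{\,1-\kappa_2}\big),\qquad
\mathcal F(a)=\frac16+\frac1{4\sinh^2a}-\frac{a^2\cosh^2a}{4\sinh^4a}.\tag{9}
$$

First consider a fixed transition point. Let $N_c\in\{1,2\}$ be the number of vanishing $\gamma_e$; errors may now depend on the nonvanishing one. A change of variables in (6) gives $\Phi(x,\Gamma,0)=\langle(\Theta-x/\Gamma^2)_+\rangle/2x$. Hence

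$$
P_\tau(n)=\frac{N_c}{4n}\Big\langle\Big(\Theta-\frac{\sigma^2n}{\log^2\tau}\Big)_+\Big\rangle+O(n^{-1-\kappa}),\qquad P_\infty(n)\sim\frac{N_c}{12\,n}.\tag{10}
$$

The last amplitude does not depend on the disorder. For $N_c=1$, it is half the tail of the singlet-length distribution predicted for random spin chains [15].

Summing (10) when $q\le1$, and using (8) when $q>1$, we obtain as $\tau\to\infty$

$$
M_q(\tau)=\begin{cases}
O(1), & 0<q<1,\\[2pt]
\dfrac{N_c}6\log\log\tau+O(1), & q=1,\\[6pt]
\dfrac{N_c\langle\Theta^q\rangle}{4(q-1)}\Big(\dfrac{\log\tau}\sigma\Big)^{2q-2}\big(1+o(1)\big), & q>1.
\end{cases}\tag{11}
$$

Thus $M_2\sim7N_c\log^2\tau/(180\sigma^2)$. At the disorder-induced transition $w_JT=w_KT=2\pi$ of Ref. [2], the angles are uniform modulo $\pi$. Then $N_c=2$ and $\sigma^2=\pi^2/2$, so $M_2\sim7\log^2\tau/(45\pi^2)$.

Next let one exponent $\gamma$ tend to zero while the other stays away from zero. Put $\xi=\sigma^2/\gamma^2$. Rescaling (5) and using (8) gives, for $q>1$,

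$$
M_q(\infty)\sim A_q\,\xi^{\,q-1},\qquad A_q=\frac12\int\ell^q\,d\mathcal I_1,\qquad A_2=\frac16.\tag{12}
$$

Ref. [2] found that $\gamma$ generically vanishes linearly in the distance to the phase boundary. The length $\xi$ therefore diverges with exponent $2$, while the edge-state length diverges with exponent $1$.

Finally, consider the static chain $(H\psi)_k=a_{k-1}\psi_{k-1}+a_k\psi_{k+1}$. We assume that the real hoppings $a_k$ are independent and bounded, and that they alternate between two laws with densities at most $\rho$. Choose the unit of time so that $|a_k|\le1/4$.

**Theorem 4.** *Replace $U^t$ by $e^{-iHt}$, average over real $t\in[0,\tau]$, and set $Y_k=\log|a_k|$. Then (7)–(12) hold with only the term $e=0$ present.*

The proof is in Appendix E.

## VII. Discussion

We have proved a single scaling law that covers the critical lines, their crossings, and the crossover into the neighboring phases. It confirms the renormalization group exponents for the actual unitary dynamics and fixes the amplitudes. The transitions at $0$ and $\pi/T$ share the static scaling function, and their contributions add where the phase boundaries cross.

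For the static chain, (11) replaces the one-sided, finite-volume bound of Ref. [12] by an asymptotic equality in infinite volume. It attains the endpoint exponent $2q-2$. We do need a bounded density, which Ref. [12] does not.

Singular disorder, dynamics without a time average, and interactions are not covered by our results.

## Appendix A: Proof of Theorem 1

### 1. Transfer matrix

Since $G_1$ acts within cells, we may replace $U$ by $G_1^{-1}UG_1=G_2^2G_1^2$. We first cut out a finite chain by setting two distant even angles to zero.

The antiunitary involution $p\mapsto e^{-i\omega/2}G_1^{-2}\bar p$ preserves the eigenspace with eigenvalue $e^{-i\omega}$. That eigenspace is therefore spanned by fixed vectors. These are exactly the vectors for which both $e^{i\omega/4}G_1p$ and $e^{i\omega/4}G_2\bar p$ are real.

Put $z_k=e^{i\omega/4}p_k$ for odd $k$ and $z_k=e^{i\omega/4}\bar p_k$ for even $k$. The condition on bond $k$ is that $e^{-i\theta_k\sigma_x}(z_k,e^{i\omega/2}\bar z_{k+1})^{\mathsf T}$ be real. Identifying $\mathbb C$ with $\mathbb R^2$, this reads

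$$
z_{k+1}=RD_kz_k,\qquad D_k=\operatorname{diag}(\tan\theta_k,\cot\theta_k),\tag{A1}
$$

where $R$ is the rotation by $(\omega-\pi)/2$. The boundary conditions are $z\in e^{i\omega/2}\mathbb R$ on the first site and $z\in\mathbb R$ on the last. In particular, the eigenvalues are simple.

Let $z^L,z^R$ solve (A1) with the left and right boundary condition, and let $\alpha_k^L,\alpha_k^R$ be their directions modulo $\pi$. Fix sites $x<y$ away from the ends. The eigenvalues $\omega_j$ are the zeros of $\Delta(\omega)=\alpha^L_x-\alpha^R_x$ modulo $\pi$.

A matrix $\mathcal T$ of determinant one acts on directions with derivative $|z|^2/|\mathcal Tz|^2$. Hence $\Delta'(\omega_j)=\sum_k|z_k|^2/(2|z_x|^2)$, and the normalized eigenvectors satisfy

$$
\sum_{\omega_j\in\mathcal E_g}|p_j(x)p_j(y)|\le\liminf_{a\to0}\frac1{4a}\int_{\mathcal E_g}\frac{|z^R_y|}{|z^R_x|}\,\mathbf 1_{\operatorname{dist}(\Delta,\pi\mathbb Z)<a}\,d\omega.\tag{A2}
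$$

Let $e_\alpha$ be the unit vector in direction $\alpha$. Define unitary operators on $L^2(\mathbb R/\pi\mathbb Z)$ by $(\mathsf U_{\mathcal T}f)(\alpha)=f(\mathcal T\alpha)/|\mathcal Te_\alpha|$, and put $\mathcal K_k=\langle\mathsf U_{D_k}\rangle$.

Restrict to the event $|Y_{x-1}|,|Y_y|\le M$. Let $f_L$ and $f_R$ be the resulting subprobability densities of $\alpha^L_x$ and $\alpha^R_y$. These two directions and the transfer matrix $\mathcal T$ from $x$ to $y$ are independent.

Given $\mathcal T$, the density of $\alpha^R_x$ is $f_R(\mathcal T\alpha)|\mathcal Te_\alpha|^{-2}$, and the ratio in (A2) equals $|\mathcal Te_\alpha|$. Fatou's lemma and the Cauchy-Schwarz inequality therefore bound the restricted expectation of (A2) by

$$
\frac12\int_{\mathcal E_g}\|f_L\|\,\|f_R\|\,\big\|\mathcal K_x\mathsf U_R\mathcal K_{x+1}\mathsf U_R\cdots\mathcal K_{y-1}\mathsf U_R\big\|\,d\omega.\tag{A3}
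$$

### 2. The densities

Let $\varepsilon=\operatorname{dist}(\omega,\pi\mathbb Z)$, and let $O$ be the set of directions within $\varepsilon/4$ of a coordinate axis. Then $RO\cap O=\emptyset$.

The matrix $D_k$ translates $s=\log|\tan\alpha|$ by $-2Y_k$. Almost surely the incoming direction is off the axes. After a step $D_k$, the direction therefore has density at most $C/|\sin2\alpha|$. After the next rotation, its density on $O$ is at most $C/\varepsilon$.

The following step has $|Y|\le M$, so it fixes the axes and distorts angles by at most $e^{2M}$. Directions within $e^{-2M}\varepsilon/4$ of an axis thus come from $O$. All other directions obey the bound $C/|\sin2\alpha|$.

Hence $\|f_L\|^2\le\sup f_L\le Ce^{2M}/\varepsilon$. The same argument with inverse matrices applies to $f_R$.

### 3. The contraction

In the variable $s$, separately for each sign of $\tan\alpha$, the operator $\mathcal K_k$ is a convolution. Its Fourier multiplier obeys

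$$
1-|\hat{\mathcal K}(\beta)|^2=\big\langle1-\cos2\beta(Y-Y')\big\rangle\ge c\min(\beta^2,1),
$$

where $Y'$ is an independent copy of $Y$. Indeed, the density bound $\rho/\cosh y$ shows that $2\beta(Y-Y')$ lies within $a$ of $2\pi\mathbb Z$ with probability at most $Ca/\min(|\beta|,1)$.

This has the following consequence for $b\ge1$ and $\eta=c'/b^2$, with $c'$ small.

> $(*)$ If $\|f\|\le1$ and $\|\mathcal K_kf\|^2\ge(1-\eta)\|f\|^2$, then both $f$ and $\mathcal K_kf$ have norm at most $1/10$ on $|s|\le b$.

To see this, split at the frequency $\beta_0=1/(400b)$. The high-frequency part has squared norm at most $C\eta/\beta_0^2\le1/400$. The low-frequency part has squared supremum at most $\beta_0/\pi$, so its squared norm on $|s|\le b$ is also at most $1/400$.

Take $b=g+2$, so that the complement of $O$ lies in $|s|\le b$. Suppose that a unit vector $f$ had $\|\mathcal K_k\mathsf U_R\mathcal K_{k+1}f\|^2>1-\eta$. By $(*)$, both $f_1=\mathcal K_{k+1}f$ and $f_2=\mathsf U_Rf_1$ would have norm at most $1/10$ off $O$. Since $RO\cap O=\emptyset$, the norm of $f_2$ on $O$ would also be at most $1/10$. This contradicts $\|f_2\|^2>1-\eta$.

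The operator norm in (A3) is therefore at most $Ce^{-c(y-x)/g^2}$. Also $\int_{\mathcal E_g}d\omega/\varepsilon\le Cg$. The excluded event has probability at most $Ce^{-M}$, and on it the left side of (A2) is at most $1$. Choosing $M=c(y-x)/3g^2$ proves (4) for finite chains.

The finite-chain operators, extended by the identity, converge strongly to $U$. The total variation of a spectral measure on the open set $\mathcal E_g$ is lower semicontinuous under this limit. Fatou's lemma completes the proof. ∎

## Appendix B: Statistics of Pairs

Call $m$ an *$a$-minimum* if, on each side of $m$, the path $v$ reaches $v(m)+a$ before going below $v(m)$. Define $a$-maxima symmetrically. The $a$-minima and $a$-maxima alternate, and the pieces of path between them are called *$a$-slopes*.

The *depth* $h(m)$ of a local extremum is the largest $a$ for which it is an $a$-extremum. Almost surely, each local extremum belongs to exactly one pair, whose height is $h(m)$. The partner of a minimum is the top of the lower of the two barriers that separate it from lower points.

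We use the following results for unit variance. They are due to Neveu and Pitman [16] for $\mu=0$, and to Faggionato for $\mu\ne0$ (Proposition 1 and Theorem 1 of Ref. [17], where the drift is written $-\mu$).

- The $a$-slopes form a stationary alternating renewal process with independent slopes. Rising and falling slopes each occur at rate $\mu^2/(2\sinh^2\mu a)$.
- The height of a rising or falling slope exceeds $a$ by an exponential variable of rate $\mu e^{\mp\mu a}/\sinh\mu a$, respectively.
- Given that this excess equals $x$, the length has Laplace transform
$$\frac{k\sinh\mu a}{\mu\sinh ka}\,e^{-x(k\coth ka-\mu\coth\mu a)},\qquad k=\sqrt{2s+\mu^2}.$$

A slope with excess at most $da$, whose two neighbors have excess larger than $da$, is a pair. Conversely, a pair with height in $[a,a+da]$ is either a single slope or contains consecutive slopes with excess at most $da$. By independence, the rates of such pairs and such slopes differ by $O(da^2)$. Multiplying the three expressions above at $x=0$ and adding the two orientations gives (5).

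Since $y^2\cosh y/\sinh^2y$ is bounded, (5) implies $\mathcal I_\mu\le Ce^{-\mu^2\ell/2}\mathcal I_0$. The marginals of $\mathcal I_0$ are $dh/h^3$ and $d\ell/6\ell^2$. We will use these facts together with

$$
\Phi(x,\Gamma,\mu)\le\frac Cx\exp\Big(-\frac{\mu^2x}2-\frac{cx}{\Gamma^2}\Big).\tag{B1}
$$

## Appendix C: Proof of Theorem 2

It suffices to treat finite $\tau$ and large $n$.

### 1. Zero modes

Define $\Omega=\arccos[(U+U^\dagger)/2]$ and $W=\sin(\Omega/2)$. Both commute with $S$, and $W\le\Omega\le\pi W$. Let $\Pi_h$ project onto $W\le e^{-h}$, and let $\Pi'_h$ be the corresponding projection for $-U$.

Chiral symmetry gives $U=SF^\dagger SF$ with $F=G_2G_1$ [1]. For $\psi$ on one sublattice, it follows that $\|W\psi\|$ is the norm of the part of $F\psi$ on the other sublattice. Explicitly,

$$
\|W\psi\|^2=\begin{cases}
\sum_i|\sin\theta_{2i-1}\cos\theta_{2i}\,\psi_i+\cos\theta_{2i+1}\sin\theta_{2i}\,\psi_{i+1}|^2&\text{on }A,\\
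\sum_i|\cos\theta_{2i-1}\sin\theta_{2i}\,\psi_i+\sin\theta_{2i+1}\cos\theta_{2i}\,\psi_{i+1}|^2&\text{on }B.
\end{cases}
$$

Every term vanishes for a formal zero mode $\zeta$. Its modulus is $e^{V_i}/|\cos\theta_{2i-1}|$ on $A$ and $e^{-V_i}/|\sin\theta_{2i-1}|$ on $B$. Writing $\psi_i=\zeta_if_i$, we obtain

$$
\|W\psi\|^2=\sum_ib_i^2|\zeta_i|^2|f_{i+1}-f_i|^2,\tag{C1}
$$

where $b_i\le1$ is the modulus of the coefficient of $\psi_i$ above.

For an interval of cells $J\ni i$, put $Z_J=\sum_{j\in J}|\zeta_j|^2$ and $R_J=\sum_{j,j+1\in J}(b_j|\zeta_j|)^{-2}$. Some $j\in J$ has $|f_j|\le\|\psi\|Z_J^{-1/2}$. By Cauchy-Schwarz, $|f_i-f_j|\le R_J^{1/2}\|W\psi\|$. Taking $\psi$ in the range of $\Pi_h$ gives, on each sublattice,

$$
\|\Pi_h|i\rangle\|\le|\zeta_i|\big(Z_J^{-1/2}+e^{-h}R_J^{1/2}\big),\qquad
\sum_{i\in J}\|\Pi_h|i\rangle\|^2\le\big(1+e^{-h}\sqrt{Z_JR_J}\big)^2.\tag{C2}
$$

A first consequence is that, for $h\ge1$,

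$$
\langle\operatorname{Tr}\chi_0\Pi_h\rangle\le Ch^2e^{-c|\gamma_0|h}.\tag{C3}
$$

To prove this we may assume $|\gamma_0|h\ge1$. Let $J$ extend $\lceil h/|\gamma_0|\rceil\le h^2+1$ cells from $0$, in the direction in which the exponent $\pm V$ drifts upward. By the exponential maximal inequality and a union bound, the following hold except with probability $Ch^2e^{-c|\gamma_0|h}$:

- The exponent gains at least $h/2$ along $J$.
- It never falls more than $h/4$ below its initial value.
- All sines and cosines involved exceed $e^{-h/32}$ in modulus.

Then (C2) gives $\|\Pi_h|0\rangle\|\le Che^{-h/4}$, which proves (C3).

### 2. Scales

Put $u=n^\kappa$ and

$$
h_0=\frac{\sqrt n}u,\quad h_1=\sqrt n\,u^5,\quad L=\lceil nu^{11}\rceil,\quad r=\frac n{u^{40}},\quad\lambda=\log^2n,\quad\delta=\log^3n.
$$

A quantity is *negligible* if it is $O(n^{-p})$ for every $p$. We write $\approx$ for equality up to a negligible error, using the Hilbert-Schmidt norm for operators.

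For a bounded function $X$ of $U$, let $\|X\|_*^2$ be the expression for $P_\tau(n)$ in (1) with $U^t$ replaced by $U^tX$. Then $\|\cdot\|_*$ is a Hilbert seminorm and $P_\tau(n)=\|1\|_*^2$. For a spectral projection, $\|\Pi\|_*^2\le\langle\operatorname{Tr}\chi_0\Pi\rangle$.

Since $n/h_0^2=u^2$, Theorem 1 gives

$$
\|1-\Pi_{h_0}-\Pi'_{h_0}\|_*\approx0.\tag{C4}
$$

The main step is to prove

$$
\|\Pi_{h_0}\|_*^2=\tfrac12\sigma^2\,\Phi(\sigma^2n,\log\tau,\gamma_0/\sigma^2)+O(1/nu).\tag{C5}
$$

If $|\gamma_0|>u^2/\sqrt n$, then $\|\Pi_{h_0}\|_*$ and $\Phi$ are both negligible, by (C3) and (B1). We therefore assume $|\gamma_0|\le u^2/\sqrt n$.

### 3. Typical samples

We use the strong approximation theorem [18]. A walk with i.i.d. increments can be coupled to a Brownian motion $v$ of the same drift and variance so that $\max_{|i|\le N}|V_i-v(i)|>x$ has probability at most $CNe^{-cx}$. The constants depend only on a lower bound for the variance and an upper bound for an exponential moment.

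Let $\mathcal R$ be the event that the following hold on $[-4L,4L]$.

- **(R1)** All sines and cosines exceed $e^{-\lambda}$ in modulus, and $|V_i-v(x)|\le\lambda$ whenever $|x-i|\le1$.
- **(R2)** The oscillation of $v$ is below $h_0/4$ on every interval of length $n/u^4$, and below $h_1/4$ on every interval of length $nu^2$.
- **(R3)** The oscillation of $v$ exceeds $2h_1$ on every interval of length $L/2$.

The complement of $\mathcal R$ has negligible probability. For (R2), this follows from Gaussian tails and the bound on $\gamma_0$. For (R3), split the interval into about $u$ pieces of length $h_1^2$. Whatever the drift, each piece independently has an increment larger than $2h_1$ in modulus with probability at least $c$.

On $\mathcal R$ we have $\log|\zeta_i|=\pm v(i)+O(\lambda)$ and $b_i\ge e^{-2\lambda}$. Applying the second bound in (C2) to the intervals in (R2), and using translation invariance, we obtain

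$$
\operatorname{Tr}\chi_{[-L,L]}\Pi_{h_0}\le CLu^4/n\ \text{ on }\mathcal R,\qquad\|\Pi_{h_1}\|_*^2\le C/(nu^2).\tag{C6}
$$

Call the $(h_0/2)$-extrema in $[-3L,3L]$ *relevant*. On $\mathcal R$, they are at least $n/u^4$ apart. Cover $[-4L,4L]$ by consecutive blocks of length $r/4$. Let $\mathcal G$ be the part of $\mathcal R$ on which three more conditions hold.

- **(G1)** Let $v_1,\dots,v_4$ be any maxima or minima of $v$ over distinct, nonadjacent blocks. Then $|v_1-v_2+v_3-v_4|>4\delta$. For any two such values, $|v_1-v_2-a|>4\delta$ for each $a\in\{0,h_0,h_1,\log\tau\}$.
- **(G2)** No relevant extremum is within $2r$ of $\pm L$ or $\pm2L$. No pair with an endpoint in $[-L,L]$ has length within $4r$ of $n$.
- **(G3)** $\sum_{|i|\le L,\,|j|>2L}Q_{h_1}(j,i)\le e^{-\sqrt u}$.

Each combination in (G1) is the Gaussian increment over the block preceding the rightmost one, up to sign, plus an independent variable. Its density is thus at most $C/\sqrt r$. So (G1) fails with probability at most $C(L/r)^4\delta/\sqrt r=O(\delta u^{-276})$.

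By Appendix B, (G2) fails with probability at most $C(r/h_0^2+Lr/n^2)=O(u^{-29})$. By Theorem 1 and Markov's inequality, (G3) fails with negligible probability. Therefore

$$
\operatorname{Prob}(\mathcal G^c)\le Cu^{-29}.\tag{C7}
$$

On $\mathcal G$, each relevant extremum is the extremum of its block. This has two consequences.

**(a)** Consider pairs with height in $[h_0/2,2h_1]$ and an endpoint in $[-5L/2,5L/2]$. By (R3) their lengths are below $L/2$, so both endpoints are relevant. By (G1), their heights differ from one another, and from $h_0$, $h_1$ and $\log\tau$, by more than $4\delta$.

**(b)** Let $m$ be a relevant minimum. Consider an interval around $m$ on which $v\ge v(m)$, and at both ends of which $v\ge v(m)+h_0/2$. Then $v(x)\ge v(m)+\delta$ for all $x$ in this interval with $|x-m|\ge r$. Otherwise, (R2) would place the whole block of $x$ inside the interval, and its minimum would violate (G1). The symmetric statement holds for maxima.

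### 4. Spectral projections

For a relevant extremum $m$, let $\phi_m$ be the normalized restriction of $\zeta$ to the cells within $r$ of $m$. We use sublattice $B$ for minima and sublattice $A$ for maxima. These vectors are orthonormal.

**Lemma.** *Suppose $\mathcal G$ occurs, and let $\Lambda$ be $[-L,L]$ or $[-2L,2L]$. Let $h\in[h_0,h_1]$ differ by at least $\delta$ from every height in (a). Then*

$$
\Pi_h\chi_\Lambda\approx\sum_{m\in\Lambda,\ h(m)>h}|\phi_m\rangle\langle\phi_m|.\tag{C8}
$$

*Proof.* We treat sublattice $B$; for $A$, replace $v$ by $-v$. Let $X$ be the projection on the right of (C8).

First take $i\in\Lambda$ that is not within $r$ of any minimum in the sum. Follow $v$ from $i$ in both directions until it leaves the band $(v(i)-\delta/4,\ v(i)+h-\delta/2)$. By (R3), this happens within a distance $L/2$.

Suppose both exits were at the top. The lowest point $m$ between them would have depth at least $h-\delta/2$, and hence greater than $h$. Since $v(i)<v(m)+\delta/4$, property (b) would give $|i-m|<r$. By (G2) we would have $m\in\Lambda$, a contradiction.

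So one exit is at the bottom. Let $J$ run from $i$ to that exit. Then (C2) gives

$$
\|\Pi_h|i\rangle\|\le e^{-\delta/4+C\lambda}+\sqrt L\,e^{-\delta/2+C\lambda}\approx0.
$$

For each minimum in the sum, the cells within $r$ of it contribute at most $1$ plus a negligible error to $\|\Pi_h\chi_\Lambda\|_2^2$, by (C2) and (R2). Hence $\|\Pi_h\chi_\Lambda\|_2^2\le\operatorname{Tr}X$, up to a negligible error.

Conversely, each $m$ in the sum has depth at least $h+\delta$. Let $\tilde\phi_m$ be the normalized restriction of $\zeta$ to the interval around $m$ that ends where $v$ first reaches $v(m)+h+\delta/2$ on each side. By (b), $\tilde\phi_m\approx\phi_m$. Only the two boundary terms survive in (C1), so

$$
\|(1-\Pi_h)\tilde\phi_m\|\le e^h\|W\tilde\phi_m\|\le e^{-\delta/2+C\lambda}\approx0.
$$

Thus $\operatorname{Tr}X\Pi_h\approx\operatorname{Tr}X$. By (G2), $X=\chi_\Lambda X\chi_\Lambda$. Therefore

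$$
\|\Pi_h\chi_\Lambda-X\|_2^2=\|\Pi_h\chi_\Lambda\|_2^2-2\operatorname{Tr}X\Pi_h+\operatorname{Tr}X\approx0.\qquad∎
$$

### 5. Time evolution

We continue to work on $\mathcal G$. Let $m\in[-L,L]$ have $h_0<h(m)<h_1$, and let $m'$ be its partner. Put $\Pi^m=\Pi_{h(m)-\delta}-\Pi_{h(m)+\delta}$ and $\Lambda=[-2L,2L]$. By (a) and the lemma,

$$
\Pi^m\chi_\Lambda\approx|\phi_m\rangle\langle\phi_m|+|\phi_{m'}\rangle\langle\phi_{m'}|.
$$

In particular, $\phi_m\approx\Pi^m\phi_m$. By (G3), the vector $U^t\Pi^m\phi_m$ has negligible weight outside $\Lambda$. Hence, uniformly in $t$,

$$
U^t\phi_m\approx\chi_\Lambda\Pi^mU^t\phi_m\approx A_m(t)\,\phi_m+B_m(t)\,\phi_{m'}.\tag{C9}
$$

The vectors $\phi_m$ and $\phi_{m'}$ lie on opposite sublattices. The part of $U^t$ that changes the sublattice is $(U^t-U^{-t})/2$, whose modulus is $|\sin t\Omega|$. So $|B_m(t)|^2\approx\|\sin(t\Omega)\phi_m\|^2$.

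On the range of $\Pi^m$, we have $e^{-h(m)-\delta}\le\Omega\le\pi e^{-h(m)+\delta}$. By (a), either $\tau\Omega\ge e^{\delta}$ or $\tau\Omega\le\pi e^{-\delta}$ throughout this range. Up to negligible errors, the time average of $|B_m|^2$ is therefore $1/2$ if $h(m)<\log\tau$ and $0$ otherwise.

Now apply the lemma at $h_0$ and $h_1$, together with (C9):

$$
U^t(\Pi_{h_0}-\Pi_{h_1})\chi_{[-L,L]}\approx\sum_{|m|\le L,\ h_0<h(m)<h_1}\big(A_m(t)|\phi_m\rangle+B_m(t)|\phi_{m'}\rangle\big)\langle\phi_m|.
$$

Keep only the matrix elements between cells at least $n$ apart. This removes all the $A_m$ terms. By (G2), it keeps a $B_m$ term entirely if $|m-m'|\ge n$, and otherwise removes it. Different $m$ occupy disjoint columns.

The time-averaged squared Hilbert-Schmidt norm of what remains is thus $\approx\mathcal N/2$. Here $\mathcal N$ counts the extrema in $[-L,L]$ whose pair has $h_0<h<\min(h_1,\log\tau)$ and length at least $n$. Each pair has two endpoints, so Brownian scaling gives

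$$
\langle\mathcal N\rangle=4L\sigma^2\,\mathcal I_{\gamma_0/\sigma^2}\big(h_0<h<\min(h_1,\log\tau),\ \ell\ge\sigma^2n\big).
$$

It remains to account for $\mathcal G^c$. The squared norm is at most $CLu^4/n$ on $\mathcal R$, by (C6), and it is always at most $4L+2$.

Also $\langle\mathcal N^2\rangle\le C(Lu^4/n)^2$. To see this, mark the successive points at which $v$ has moved by $h_0/2$. Every $h_0$-slope contains a mark. The gaps between marks are independent, and each exceeds $n/u^4$ with probability at least $1/2$.

By (C7) and Cauchy-Schwarz, $\mathcal G^c$ thus contributes $O(Lu^{-10}/n)$ to both expectations. Dividing by the $2(2L+1)$ starting sites, we find

$$
\|\Pi_{h_0}-\Pi_{h_1}\|_*^2=\tfrac12\sigma^2\,\Phi(\sigma^2n,\log\tau,\gamma_0/\sigma^2)+O(1/nu^{10}).
$$

Here we have restored the ranges $h<h_0$ and $h>h_1$. The first is negligible by (B1), and the second has mass at most $C/h_1^2=C/nu^{10}$.

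The right side is $O(1/n)$. The triangle inequality and (C6) now give (C5).

### 6. The two quasienergies

Applied to $-U$, Eq. (C5) evaluates $\|\Pi'_{h_0}\|_*^2$, since $\Phi$ is even in $\mu$. By (C4), only the cross term between $\Pi_{h_0}$ and $\Pi'_{h_0}$ remains.

If $\tau<n^2$, both squared seminorms are $O(1/nu)$, by (C5) and (B1). So is the cross term.

If $\tau\ge n^2$, let $\bar\chi$ be the time average of $U^{-t}\chi_{\{|j|\ge n\}}U^t$, and put $X=\Pi_{h_0}\bar\chi\,\Pi'_{h_0}$. Telescoping the time average gives $\|U^{-1}XU-X\|\le2/\tau$. On the ranges of the two projections, $U$ is within $\pi e^{-h_0}$ of $+1$ and $-1$, respectively. Hence $\|U^{-1}XU+X\|\le\|X\|$. It follows that $\|X\|\le2/\tau$, so the cross term is $O(n^{-2})$. This proves (7). ∎

## Appendix D: Proof of Theorem 3

We first bound the far tail. For $n\ge8\ell_*$,

$$
P_\tau(n)\le Cn^Ce^{-c(n/\ell_*)^{1/3}}.\tag{D1}
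$$

To prove this, let $t_0\in\{0,1\}$ be the parity of $t$. Since $U^{t_0}$ moves the particle by at most one cell, we may replace $U^t$ by $U^t-U^{t_0}$ in (1). Put $g=\ell_*^{1/2}(n/\ell_*)^{1/3}$ and decompose the identity into $\Pi_g$, $\Pi_g'$ and the remainder.

Theorem 1 bounds the contribution of the remainder, since $n/g^2=(n/\ell_*)^{1/3}$. For $\Pi_g$, the definition of $\ell_*$ leaves two cases:

- If $|\gamma_0|\ge\ell_*^{-1/2}$, we use (C3).
- Otherwise $\log\tau\le\ell_*^{1/2}\le g/2$, and $\|(U^t-U^{t_0})\Pi_g\|\le\pi\tau e^{-g}\le\pi e^{-g/2}$.

The projection $\Pi'_g$ is treated in the same way. This proves (D1), uniformly in $\tau$.

Now insert (7) into the sum (1) for $n\le\ell_*^{1+\epsilon}$. The accumulated error is at most $C\sum_{n\le\ell_*^{1+\epsilon}}n^{q-2-\kappa}$. For small $\epsilon$, this is $O(\ell_*^{\,q-1-\kappa_q})$ with some $0<\kappa_q<q-1$. Larger $n$ contribute $O(1)$ to both sides, by (D1) and (B1).

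For each $e$, the main term sums to $\frac12\sigma^2\int_{h<\log\tau}\lfloor\ell/\sigma^2\rfloor^q\,d\mathcal I_{\gamma_e/\sigma^2}$. By (B1), removing the integer part costs $O(1+\log\ell_*+\ell_*^{\,q-2})$. This proves (8).

For $q=2$, rescale to $\mu=1$ and put $y(h)=1/\sinh h$. Differentiating (5) twice at $s=0$ gives

$$
\int_\ell\ell^2\,\mathcal I_1(dh,d\ell)=-y'\,(-y+hy'+h^2y'')\,dh=\tfrac12\,d\big(y^2-h^2y'^2\big).
$$

Since $y^2-h^2y'^2\to-2/3$ as $h\to0$, integration gives (9). ∎

## Appendix E: The Static Chain

In Appendices C and D, set $W=\Omega=|H|$, omit $\Pi'_h$, and take $t_0=0$. The zero modes have moduli $e^{V_i}$ on $A$ and $e^{-V_i}/|a_{2i-1}|$ on $B$. Equation (C1) holds with $b_i=|a_{2i-1}|$ and $b_i=|a_{2i}|$, respectively. The density of $Y_k$ is again at most $C/\cosh y$.

With hoppings in place of sines and cosines, those appendices apply unchanged. It remains to prove Theorem 1 on the energy set $e^{-g}<|E|<1$.

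The vector $z_k=(a_k\psi_{k+1},\psi_k)$ satisfies (A1) with

$$
D_k=\operatorname{diag}(a_k^{-1},a_k),\qquad R=\begin{pmatrix}E&-1\\1&0\end{pmatrix}.
$$

The Wronskian identity gives $|\Delta'|=\|\psi\|^2/|z_x|^2$ at an eigenvalue. Since $|\psi_k|\le|z_k|$, the bounds (A2) and (A3) hold with an extra factor $2$.

Let $\varepsilon=|E|$ and $w=\tan\alpha$. The matrix $R$ acts as $w\mapsto1/(E-w)$ and has bounded distortion on angles. Choose a constant $\Xi\ge2$ with $\operatorname{Prob}(|Y_k|>\log\Xi)\le1/10$ for all $k$. Define

$$
O_0=\{|w|<\varepsilon/\Xi\},\qquad O_\infty=\{|w|>\Xi/\varepsilon\},\qquad O=O_0\cup O_\infty.
$$

Both $RO_0$ and $R^{-1}O_\infty$ are disjoint from $O$.

**The densities.** We now restrict the last two diagonal steps to $|Y|\le M$. The bounds of Appendix A.2 then proceed as follows.

1. After any step $RD_k$, the density on $O_\infty$ is at most $C/\varepsilon$.
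2. After the first restricted step, it is at most $Ce^{2M}/\varepsilon$ on $|w|\ge1$.
3. Since $R^{-1}O_0\subset\{|w|\ge1\}$, this bound holds on all of $O$ after the next $R$.
4. After the second restricted step, the density is at most $Ce^{4M}/\varepsilon$ everywhere.

The substitution $w\to1/w$ exchanges $R$ and $R^{-1}$, so the same bound holds for $f_R$.

**The contraction.** Use $(*)$ with $b=g+\log\Xi$. Suppose that a unit vector $f$ has $\|\mathcal K\mathsf U_R\mathcal K'\mathsf U_R\mathcal K''f\|^2>1-\eta$, for three consecutive convolutions. Put

$$
f_1=\mathcal K''f,\qquad f_2=\mathsf U_Rf_1,\qquad f_3=\mathcal K'f_2,\qquad f_4=\mathsf U_Rf_3.
$$

Each $f_j$ has norm at most $1/10$ off $O$. Since $RO_0$ and $R^{-1}O_\infty$ avoid $O$, the norms of $f_2$ on $O_0$ and of $f_3$ on $O_\infty$ are also at most $1/10$.

By the choice of $\Xi$, the block of $\mathcal K'$ from $O_\infty$ to $O_0$ has norm at most $1/10$. Thus $f_3$ has norm at most $3/10$ on $O_0$. Altogether $\|f_3\|\le1/2$, which contradicts $\|f_3\|^2>1-\eta$.

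The proof now concludes as in Appendix A, with $M=c(y-x)/5g^2$. ∎
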